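\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\F}{\mathbb F}

\begin{document}

\title[Extending partial automorphisms]
{Extending partial automorphisms of Steiner systems and of structures with functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $A$ is a finite structure with relations and with partial or set-valued functions of any arities, then $A$ is a substructure of a finite structure $B$ whose automorphisms extend all isomorphisms between substructures of $A$. The extensions can be chosen coherently, and $B$ lies in every free amalgamation class containing $A$. If $A$ is a partial Steiner system $S(2,k)$ then, for every sufficiently large admissible $u$, all isomorphisms between closed subsets of $A$ extend to automorphisms of one Steiner system $S(2,k,u)$. These results answer questions of Evans, Hubi\v cka, Kone\v cn\'y and Ne\v set\v ril.
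\end{abstract}

\maketitle

\section{Introduction}

Hrushovski \cite{Hr} showed that every finite graph $A$ is an induced subgraph of a finite graph whose automorphisms extend all isomorphisms between induced subgraphs of $A$. A class of finite structures for which the corresponding statement holds has the \emph{extension property for partial automorphisms}, or EPPA. Do Steiner triple systems have this property? Two points of a triple determine the third, so here one considers isomorphisms between \emph{closed} sets of points, those containing every block that they meet at least twice. The question was left open by Evans, Hubi\v cka and Ne\v set\v ril \cite{EHN}, even when the larger system is allowed to be partial, and was asked again by Hubi\v cka, Kone\v cn\'y and Ne\v set\v ril \cite{HKN}.

We answer it for every block size. A \emph{partial $S(t,k)$} is a set of points with a family of $k$-subsets, called blocks, such that any $t$ points are in at most one block. It is a \emph{Steiner system} $S(t,k,u)$ if it has $u$ points and any $t$ of them are in a block. For $t=2$, call $u$ \emph{admissible} if $k-1$ divides $u-1$ and $k(k-1)$ divides $u(u-1)$.

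\begin{theorem}\label{steiner}
If $k\ge3$ and $A$ is a finite partial $S(2,k)$, then there is an integer $N_A$ such that, for each admissible $u\ge N_A$, there is an $S(2,k,u)$ $U\supseteq A$ with the following properties: the blocks of $U$ contained in $A$ are the blocks of $A$, and every isomorphism between closed subsets of $A$ extends to an automorphism of $U$.
\end{theorem}

The difficulty is that the block through two points is a \emph{binary} function of those points. EPPA was open even for the class of all finite sets with one partial binary function \cite{HKN}. Our main theorem allows functions of all arities. (The terminology is explained in Section~\ref{structures}.)

\begin{theorem}\label{main}
If $A$ is a finite structure with relations and set-valued functions, then $A$ is a substructure of a finite structure $B$ such that
\begin{itemize}
\item[(i)] each isomorphism $p$ between substructures of $A$ extends to some $\bar p\in\Aut B$,
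\item[(ii)] the map $p\mapsto\bar p$ is coherent, and
\item[(iii)] each irreducible substructure of $B$ is sent into $A$ by an automorphism of $B$.
\end{itemize}
\end{theorem}

Part (iii) keeps $B$ inside the class from which $A$ was taken:

\begin{theorem}\label{free}
Every free amalgamation class of finite structures with relations and set-valued functions has coherent EPPA. In particular, so does the class of finite partial $S(t,k)$, whenever $2\le t<k$.
\end{theorem}

For structures having only relations, Theorem~\ref{main}(i) is due to Herwig \cite{He}; Hodkinson and Otto \cite{HO} added (iii), and Siniora and Solecki \cite{SS} added (ii). Unary functions were dealt with in \cite{EHN,HKN}, and the latter paper also treats some non-unary functions of a restricted kind. Theorem~\ref{free} removes the restriction on arities, as asked for in \cite{EHN}.

Cameron \cite{Ca} embedded any partial Steiner triple system in Steiner triple systems of all large admissible orders so that its \emph{automorphisms} extend. Doyen and Kantor \cite{DK} showed that this can be done without creating further automorphisms. They first enlarge the given systems so that certain subsystems become recognizable. Then they apply a construction of Moore \cite{Mo}, in which each point is replaced by an abelian group and each triple by the solutions of one equation.

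Our proof of Theorem~\ref{main} has a similar shape. We enlarge the \emph{points} of $A$ to sets, in such a way that taking a closure becomes taking a union (Lemma~\ref{sets}). This is the step that disposes of the arities. Then we impose one equation of Moore's type on each union, with a right-hand side from which the closed set can be recognized (Lemma~\ref{sums}). The outcome is Proposition~\ref{key}, from which Theorem~\ref{main} follows quickly. This part of the paper is elementary and self-contained, but the bounds are enormous (Remark~\ref{bounds}).

In Section~\ref{steinersection} we use Moore's construction, together with a decomposition theorem for graphs, in order to deduce Theorem~\ref{steiner}. Section~\ref{corollaries} contains consequences for quasigroups and for automorphism groups of countable structures. It also contains a short proof of the theorem of Auinger, Bitterlich and Otto \cite{ABO} on $F$-inverse covers, whose relation to our results is discussed in Remark~\ref{comparison}.

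\section{Background}

\subsection{Structures}\label{structures}
We use the conventions of \cite{EHN,HKN}. A language consists of finitely many relation and function symbols, each of positive arity. In a \emph{structure} $A$, an $n$-ary relation symbol $R$ is interpreted as a subset $R^A$ of $A^n$, and an $n$-ary function symbol $f$ as a map $f^A$ from $A^n$ to the set of subsets of $A$. Partial functions are the case in which all values have size at most 1.

A subset $C$ is \emph{closed} if $f^A(\mathbf a)\subseteq C$ for all $f$ and all tuples $\mathbf a$ from $C$. The \emph{substructures} of $A$ are its closed subsets, including $\emptyset$, with the induced relations and functions. A \emph{partial automorphism} is an isomorphism between two substructures. A partial $S(t,k)$ is viewed as a structure with one $t$-ary function, sending $t$ distinct points of a block to that block and all other tuples to $\emptyset$.

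Maps act on the left. An assignment $p\mapsto\bar p$ of elements of a group to partial bijections is \emph{coherent} if
\[
\overline{rp}=\bar r\,\bar p\qquad\text{whenever }\ran p=\dom r .
\]
This implies that identity maps are sent to 1 and inverses to inverses. A class has \emph{coherent EPPA} if each member $A$ is a substructure of a member $B$ satisfying (i) and (ii) of Theorem~\ref{main}.

Call a tuple \emph{active} if it belongs to a relation or if some function has a nonempty value on it. A structure $E$ is the \emph{free amalgam} of its substructures $E_1$ and $E_2$ if $E=E_1\cup E_2$ and each active tuple lies in $E_1$ or in $E_2$. It is \emph{irreducible} if it is not the free amalgam of two proper substructures. A \emph{free amalgamation class} is a class of finite structures closed under isomorphisms, substructures and free amalgams.

\subsection{Moore's construction}\label{moore}
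Given Steiner triple systems $V$ and $X\subset Y$, identify $Y-X$ with an abelian group $Z$. Moore \cite{Mo} obtains a Steiner triple system on $X\cup(V\times Z)$ by putting a copy of $Y$ on each set $X\cup(\{v\}\times Z)$ and, above each triple $v_1,v_2,v_3$ of $V$, taking the triples
\begin{equation}\label{mooreeq}
(v_1,z_1),\ (v_2,z_2),\ (v_3,z_3)\qquad\text{with }z_1+z_2+z_3=0
\end{equation}
(see \cite[Sec.~2.1]{DK}). Three features of this construction have counterparts below. The equation is symmetric, so automorphisms of $V$ lift. It can be solved for any one unknown, so it places no restriction on a proper subset of the unknowns. Finally, $X$ can be used to adjust the number of points.

\subsection{Enlarging the points of $A$}\label{enlarging}
Until Section~\ref{completion} we need only the following data: a set $A$ of finite size $n\ge1$, and a set $I$ of partial bijections of $A$ that is closed under composition and inversion and contains ${\rm id}_A$ and the empty map. The partial automorphisms of a structure form such a set.

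Call the domains of the members of $I$ \emph{closed}. If $C$ is closed then ${\rm id}_C\in I$. It follows that intersections of closed sets are closed, so each $X\subseteq A$ lies in a smallest closed set $\cl X$. It also follows that each $p\in I$ maps the closed subsets of $\dom p$ bijectively onto those of $\ran p$. In particular, $p\cl X=\cl{pX}$ for $X\subseteq\dom p$.

\begin{lemma}\label{sets}
There are a finite linearly ordered set $W$ and distinct nonempty subsets $W_x$ $(x\in A)$ such that, writing $W_X:=\bigcup_{x\in X}W_x$,
\begin{itemize}
\item[(i)] if $C$ is closed and $W_X\subseteq W_C$, then $X\subseteq C$,
\item[(ii)] $W_{\cl X}=\bigcup_{x\in X}W_{\cl x}$ for every $X\subseteq A$, and
\item[(iii)] there is a coherent map $p\mapsto\sigma_p$ from $I$ to $\Sym(W)$ such that $\sigma_pW_x=W_{px}$ for all $x\in\dom p$, and $\sigma_p$ is increasing on $W-W_{\dom p}$.
\end{itemize}
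\end{lemma}

\begin{proof}
Let $\mathcal F$ consist of the closed sets and the singletons. This family is closed under intersection. For $F\in\mathcal F$ put $g(F):=(2n)^{n-|F|}$, and define integers $w(F)$ by downward induction, using
\[
\sum_{F\subseteq F'\in\mathcal F}w(F')=g(F).
\]
Then $0<w(F)\le g(F)$. Indeed, if this holds for all larger members of $\mathcal F$, then
\[
0\le\sum_{F\subsetneq F'\in\mathcal F}w(F')\le g(F)\Big(\big(1+\tfrac1{2n}\big)^n-1\Big)<g(F).
\]
Let $W$ be a set whose elements $e$ carry labels $F_e\in\mathcal F$, each label $F$ being used $w(F)$ times. Order $W$ arbitrarily, and put
\[
W_x:=\{e\in W\mid x\notin F_e\},\qquad\text{so that}\qquad W-W_X=\{e\in W\mid X\subseteq F_e\}.
\]
An element labeled $\emptyset$ is in every $W_x$, and one labeled $\{x\}$ is in $W_y-W_x$ for all $y\ne x$. Thus the sets $W_x$ are nonempty and distinct.

(i) An element labeled $C$ is not in $W_C$, hence not in $W_X$. Therefore $X\subseteq C$.

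(ii) This is trivial if $|X|\le1$. Otherwise, any label containing $X$ is closed and so contains $\cl X$. Then $W_X=W_{\cl X}$, and the stated union lies between these two sets.

(iii) For a closed set $C$, the cells
\[
W[C,F]:=\{e\in W\mid F_e\cap C=F\}\qquad(F\in\mathcal F,\ F\subseteq C)
\]
partition $W$. Counting the elements whose labels contain $F$ gives
\[
\sum_{F'\in\mathcal F,\ F\subseteq F'\subseteq C}|W[C,F']|=(2n)^{n-|F|}.
\]
A member $p\colon C\to C'$ of $I$ induces a bijection, preserving sizes and inclusions, from the members of $\mathcal F$ inside $C$ to those inside $C'$. By downward induction on $F$, the last equations give $|W[C,F]|=|W[C',pF]|$.

Let $\sigma_p$ map each $W[C,F]$ onto $W[C',pF]$ by the increasing bijection. This is coherent, since a composite of increasing bijections is increasing. If $x\in C$ then $W_x$ is the union of the cells $W[C,F]$ with $x\notin F$, so $\sigma_pW_x=W_{px}$. Finally, $W-W_C$ is the single cell $W[C,C]$.
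\end{proof}

Representing a point by the closed sets that miss it is standard in lattice theory. Padding sets until partial automorphisms are induced by permutations is the idea of the short proof of Hrushovski's theorem given by Herwig and Lascar \cite{HL}. What we need is to have both at once.

\subsection{Decomposing graphs}
The following theorem will be used only in Section~\ref{steinersection}. It is the case of graphs in a result of Keevash \cite{Ke}; see also \cite[Theorem~1.1]{GKLO}. A \emph{$K_k$-decomposition} of a graph is a family of $k$-cliques containing each edge exactly once.

\begin{theorem}\label{keevash}
Given $k\ge3$ and $0<\theta\le1$, there are $\varepsilon>0$ and positive integers $h$ and $n_0$ such that a graph on $n\ge n_0$ vertices has a $K_k$-decomposition whenever
\begin{itemize}
\item[(i)] all degrees are divisible by $k-1$ and the number of edges is divisible by $\binom k2$, and
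\item[(ii)] for $1\le j\le h$, the number of common neighbors of any $j$ distinct vertices differs from $\theta^jn$ by at most $\varepsilon\theta^jn$.
\end{itemize}
\end{theorem}

\section{Proof of Theorem~\ref{main}}

Keep $A$, $I$, $W$ and $\sigma_p$ as in Section~\ref{enlarging}. The permutations $\sigma_p$ already extend the members of $I$, but the group they generate is too large. For a triple $x,y,z$ of a Steiner triple system, it may contain an element that fixes $W_x$ and $W_y$ and moves $W_z$ inside $W_x\cup W_y$. We repair this in Section~\ref{equations}, prepare for Theorem~\ref{main}(iii) in Section~\ref{cliques}, and then construct $B$.

\subsection{Preliminaries and notation}
We will construct a finite group $\Gamma$ acting on a finite set $\Omega\supseteq W$ with the following properties. The sets $\gamma W$, $\gamma\in\Gamma$, are called \emph{translates}.
\begin{itemize}
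\item[(P1)] There is a coherent map $p\mapsto\gamma_p$ from $I$ to $\Gamma$ such that $\gamma_p$ agrees with $\sigma_p$ on $W_{\dom p}$.
\item[(P2)] If $\gamma\in\Gamma$, $C$ is closed and $\gamma W_C\subseteq W$, then there is a $p\in I$ with domain $C$ such that $\gamma W_x=W_{px}$ for all $x\in C$.
\item[(P3)] If $S\subseteq\Omega$ and any two points of $S$ (equal or not) lie in a common translate, then $S$ lies in a translate.
\end{itemize}

Let $\mathcal P$ be the set of all partial functions from $A$ to the set of subsets of $W$. The group $\Sym(W)$ acts on $\mathcal P$ by $(\sigma\phi)(x):=\sigma(\phi(x))$. Hence it acts on the abelian group $M$ of all subsets of $\mathcal P$, in which addition is symmetric difference. For $p\in I$ let $\phi_p\in\mathcal P$ be the function $x\mapsto W_{px}$ on $\dom p$. For $\emptyset\ne S\subseteq W$ put
\[
d(S):=\{\phi_p\mid p\in I,\ W_{\ran p}=S\}\in M .
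\]
Thus $d(S)=0$ unless $S=W_C$ for a closed set $C$, in which case $d(S)$ records how the sets $W_x$, $x\in C$, are placed inside $S$.

\begin{lemma}\label{invariant}
If $p\in I$ and $\emptyset\ne S\subseteq W_{\dom p}$, then $d(\sigma_pS)=\sigma_pd(S)$.
\end{lemma}

\begin{proof}
Let $r\in I$ with $W_{\ran r}=S$. By Lemma~\ref{sets}(i), $\ran r\subseteq\dom p$. Then $\sigma_p\phi_r=\phi_{pr}$ and $W_{\ran pr}=\sigma_pS$. Thus $\sigma_pd(S)\subseteq d(\sigma_pS)$. For the reverse inclusion apply this to $p^{-1}$ and $\sigma_pS$.
\end{proof}

\subsection{An equation like Moore's}\label{equations}
We now use one equation like \eqref{mooreeq} for each nonempty $S\subseteq W$, with right-hand side $d(S)$. The valuation functions of \cite{HKN} are a closely related device, and the use of a linear order to obtain coherence is as in \cite{SS,HKN}.

\begin{lemma}\label{sums}
There is a finite group $\Gamma_0$ acting on a finite set $\Omega_0\supseteq W$ and satisfying {\rm(P1)} and {\rm(P2)}.
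\end{lemma}

\begin{proof}
A \emph{flag} is a pair $(e,S)$ with $e\in S\subseteq W$. Let $T$ be the group of all functions from the set of flags to $M$, on which $\Sym(W)$ acts by $(\sigma t)(\sigma e,\sigma S):=\sigma(t(e,S))$. For $t\in T$ and $\emptyset\ne S\subseteq W$ write
\[
t[S]:=\sum_{e\in S}t(e,S).
\]
Let $\Gamma_0$ be the group of all permutations
\[
\gamma\colon t\mapsto\sigma t+t_0\qquad(\sigma\in\Sym(W),\ t_0\in T,\ t_0[S]=0\text{ for all }S)
\]
of $T$; we say that $\gamma$ \emph{lies over} $\sigma$. Let $t_e$ be the restriction of $t$ to the flags with first entry $e$, and put
\[
\Omega_0:=\{(e,t_e)\mid e\in W,\ t\in T\}.
\]
Since $(\gamma t)_{\sigma e}$ depends only on $\gamma$ and $t_e$, the rule $\gamma(e,t_e):=(\sigma e,(\gamma t)_{\sigma e})$ defines an action of $\Gamma_0$ on $\Omega_0$.

Fix $\chi\in T$ with $\chi[S]=d(S)$ for all $S$, and \emph{identify each $e\in W$ with $(e,\chi_e)$}. If $\gamma$ lies over $\sigma$, then $\chi':=\gamma\chi$ satisfies
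\begin{equation}\label{solve}
\chi'[\sigma S]=\sigma d(S)\qquad\text{for all }\emptyset\ne S\subseteq W.
\end{equation}
Conversely, each solution $\chi'$ of \eqref{solve} is $\gamma\chi$ for exactly one $\gamma$ over $\sigma$, namely the one with $t_0=\chi'-\sigma\chi$.

\smallskip
(P1): For a closed set $C$, call a flag $(e,S)$ \emph{$C$-free} if $S\not\subseteq W_C$ and $e$ is the least element of $S-W_C$. Let $p\colon C\to C'$ be in $I$. We claim that \emph{there is a unique $\gamma_p$ over $\sigma_p$ such that $\gamma_p\chi-\chi$ vanishes on all flags that are not $C'$-free}.

We have to solve \eqref{solve} for $\sigma=\sigma_p$, changing $\chi$ only on $C'$-free flags. Different equations involve disjoint sets of flags. If $S\subseteq W_C$, then the equation for $S$ involves no $C'$-free flag, and it holds for $\chi'=\chi$ by Lemma~\ref{invariant}. Otherwise it involves exactly one $C'$-free flag, and determines the value there. This proves the claim.

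If $e\in W_C$ then $\sigma_pe\in W_{C'}$ is not the first entry of a $C'$-free flag. Hence $\gamma_p(e,\chi_e)=(\sigma_pe,\chi_{\sigma_pe})$, so $\gamma_p$ agrees with $\sigma_p$ on $W_C$.

Let $r\colon C'\to C''$ be in $I$. By Lemma~\ref{sets}(iii), $\sigma_r$ sends $C'$-free flags to $C''$-free flags. Consequently
\[
\gamma_r\gamma_p\chi-\chi=\sigma_r(\gamma_p\chi-\chi)+(\gamma_r\chi-\chi)
\]
vanishes on all flags that are not $C''$-free. Since $\gamma_r\gamma_p$ lies over $\sigma_r\sigma_p=\sigma_{rp}$, uniqueness gives $\gamma_r\gamma_p=\gamma_{rp}$.

\smallskip
(P2): We may assume that $C\ne\emptyset$. Let $S:=W_C$, and let $\gamma$ lie over $\sigma$. The hypothesis $\gamma S\subseteq W$ says that $(\gamma\chi)_{\sigma e}=\chi_{\sigma e}$ for all $e\in S$, and then $\gamma$ agrees with $\sigma$ on $S$. By \eqref{solve},
\[
\sigma d(S)=(\gamma\chi)[\sigma S]=\chi[\sigma S]=d(\sigma S).
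\]
As $\phi_{{\rm id}_C}\in d(S)$, it follows that $\sigma\phi_{{\rm id}_C}=\phi_p$ for some $p\in I$. This means that $\dom p=C$ and $\gamma W_x=\sigma W_x=W_{px}$ for all $x\in C$.
\end{proof}

\subsection{Removing cliques}\label{cliques}
The next step is the construction of Hodkinson and Otto \cite{HO}, in the coherent form of \cite{SS}. We include the argument since we need to retain (P2).

\begin{lemma}\label{clique}
There is a finite group $\Gamma$ acting on a finite set $\Omega\supseteq W$ and satisfying {\rm(P1)}, {\rm(P2)} and {\rm(P3)}.
\end{lemma}

\begin{proof}
Start with Lemma~\ref{sums}, and replace $\Omega_0$ by the union of the translates of $W$. Call $Q\subseteq\Omega_0$ \emph{bad} if it lies in no translate. In that case $|Q|\ge2$, and we put $N_Q:=\{1,\dots,|Q|-1\}$.

Let $\Omega$ consist of the pairs $(e,\xi)$, where $e\in\Omega_0$ and $\xi$ assigns to each bad set $Q\ni e$ an element $\xi(Q)$ of $N_Q$. Let $\Gamma$ consist of the pairs $(\gamma,\pi)$, where $\gamma\in\Gamma_0$ and $\pi$ assigns to each bad set $Q$ a permutation $\pi_Q$ of $N_Q=N_{\gamma Q}$. The product $(\gamma',\pi')(\gamma,\pi)$ is $(\gamma'\gamma,\,Q\mapsto\pi'_{\gamma Q}\pi_Q)$, and the action is
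\[
(\gamma,\pi)(e,\xi):=(\gamma e,\xi'),\qquad\text{where }\xi'(\gamma Q):=\pi_Q(\xi(Q)).
\]
A bad set $Q$ is not contained in $W$, so we can choose an injection $\rho_Q\colon Q\cap W\to N_Q$. Identify $e\in W$ with $(e,\,Q\mapsto\rho_Q(e))\in\Omega$.

\smallskip
(P1): Let $p\colon C\to C'$ be in $I$. For each bad $Q$, the element $\gamma_p\in\Gamma_0$ maps $Q\cap W_C$ onto $\gamma_pQ\cap W_{C'}$. Let $\pi_Q$ send $\rho_Q(e)$ to $\rho_{\gamma_pQ}(\gamma_pe)$ for $e\in Q\cap W_C$, and be increasing on the rest of $N_Q$. Then $(\gamma_p,\pi)$ agrees with $\sigma_p$ on $W_C$. Both parts of the definition of $\pi_Q$ are compatible with composing $p$ with a member of $I$ having domain $C'$, so these choices are coherent.

\smallskip
(P2): If $(\gamma,\pi)$ sends $W_C$ into $W$, then $\gamma$ does so too, and by the same map. Now use (P2) for $\Gamma_0$.

\smallskip
(P3): If distinct points $(e,\xi)$ and $(e',\xi')$ lie in a common translate, then $e\ne e'$, and $\xi(Q)\ne\xi'(Q)$ for every bad $Q\supseteq\{e,e'\}$. For, this holds in $W$ and is preserved by $\Gamma$. Thus a set $S$ as in (P3) projects bijectively onto a set $Q_0\subseteq\Omega_0$. If $Q_0$ were bad, the values $\xi(Q_0)$ would be $|Q_0|$ distinct elements of $N_{Q_0}$, which is impossible.

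After applying an element of $\Gamma$ we may therefore assume that $Q_0\subseteq W$. For each bad $Q$, the values $\xi(Q)$ with $(e,\xi)\in S$ and $e\in Q$ are distinct, so some $\pi_Q$ sends each of them to the corresponding $\rho_Q(e)$. Then $(1,\pi)S\subseteq W$.
\end{proof}

\subsection{Recognizing closed sets}
Let $\Gamma$ and $\Omega$ be as in Lemma~\ref{clique}. Identify $x\in A$ with the ordered pair $(W_x,W_{\cl x})$ of subsets of $\Omega$; this is possible since the sets $W_x$ are distinct. Put
\[
B:=\{\gamma x\mid\gamma\in\Gamma,\ x\in A\}.
\]
The \emph{support} of a point of $B$ is its second entry: $\supp(\gamma x)=\gamma W_{\cl x}$.

\begin{prop}\label{key}
Let $\gamma\in\Gamma$ and $X\subseteq A$.
\begin{itemize}
\item[(i)] For each $p\in I$, the permutation of $B$ induced by $\gamma_p$ extends $p$.
\item[(ii)] If $y\in\cl X$ then $\supp(\gamma y)\subseteq\bigcup_{x\in X}\supp(\gamma x)$.
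\item[(iii)] Every point of $B$ whose support is contained in $W$ lies in $A$.
\item[(iv)] The restriction of $\gamma$ to $A\cap\gamma^{-1}A$ belongs to $I$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose that $p\in I$ and $\gamma W_x=W_{px}$ for all $x\in\dom p$. For such $x$ we then have $\gamma W_{\cl x}=W_{p\cl x}=W_{\cl{px}}$, and hence $\gamma x=px$. In view of (P1), this proves (i). Part (ii) is immediate from Lemma~\ref{sets}(ii).

Now let $X:=\{x\in A\mid\supp(\gamma x)\subseteq W\}$. By Lemma~\ref{sets}(ii), $\gamma W_{\cl X}\subseteq W$. By (P2) and the preceding paragraph, $\gamma$ agrees on $\cl X$ with some $p\in I$ having domain $\cl X$. Then
\[
X\subseteq\cl X\subseteq A\cap\gamma^{-1}A\subseteq X.
\]
Equality holds throughout, which proves (iii) and (iv).
\end{proof}

\subsection{Completion of proof}\label{completion}
Let $A$ be as in Theorem~\ref{main}; we may assume that it is not empty. Let $I$ be its set of partial automorphisms. Make $B$ into a structure by setting
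\[
R^B:=\bigcup_{\gamma\in\Gamma}\gamma R^A,\qquad f^B(\gamma\mathbf a):=\gamma f^A(\mathbf a)
\]
for $\gamma\in\Gamma$ and tuples $\mathbf a$ from $A$, with $f^B=\emptyset$ on all remaining tuples.

If $\gamma\mathbf a=\delta\mathbf a'$ for tuples $\mathbf a,\mathbf a'$ from $A$, then by Proposition~\ref{key}(iv) $\delta^{-1}\gamma$ restricts to a partial automorphism of $A$ sending $\mathbf a$ to $\mathbf a'$. Hence $\gamma f^A(\mathbf a)=\delta f^A(\mathbf a')$, and $\mathbf a\in R^A$ if and only if $\mathbf a'\in R^A$. This shows that $f^B$ is well-defined and (taking $\delta=1$) that $A$ is a substructure of $B$. Clearly $\Gamma$ acts on $B$ by automorphisms. Thus (i) and (ii) of the theorem follow from Proposition~\ref{key}(i) and (P1).

For (iii), let $E$ be a substructure of $B$ and let $S$ be the union of the supports of its points. If $\gamma S\subseteq W$ for some $\gamma\in\Gamma$, then $\gamma E\subseteq A$ by Proposition~\ref{key}(iii). Otherwise, by (P3) there are $e_1,e_2\in S$ lying in no common translate of $W$. Put
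\[
E_i:=\{b\in E\mid e_i\notin\supp b\}\qquad(i=1,2).
\]
These are proper subsets of $E$, and they are closed by Proposition~\ref{key}(ii). The support of a point lies in a single translate of $W$, and so do the supports of all entries of an active tuple. That translate misses $e_1$ or $e_2$. Hence each point and each active tuple of $E$ lies in $E_1$ or in $E_2$, so $E$ is not irreducible. \qed

\begin{proof}[Proof of Theorem~\ref{free}]
Let $A$ belong to a free amalgamation class $\mathcal K$, and let $B$ be as above. Each substructure of $B$ is either isomorphic to a substructure of $A$ or a free amalgam of two smaller substructures. By induction on size all of them are in $\mathcal K$, including $B$.

A closed subset of a partial $S(t,k)$ is again one. So is a free amalgam of two such systems, since a block that meets the common closed subset in $t$ points is contained in it.
\end{proof}

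\begin{remark}\label{bounds}
{\bf Bounding $|B|$.} We have $|W|=(2n)^n$. Each of the passages from $W$ to $\Omega_0$ and from $\Omega_0$ to $\Omega$ costs two exponentials, and $|B|\le(|\Omega|+1)^{2|W|}$. Thus $|B|$ is at most a five times iterated exponential of $O(n\log n)$, whatever the language. No attempt has been made to economize.
\end{remark}

\begin{remark}\label{comparison}
Proposition~\ref{key}(i),(iv) is closely related to work of Otto \cite{Ot} on finite realizations of overlap patterns, and to the theorem of \cite{ABO} restated below as Corollary~\ref{finverse}. In fact, an $F$-inverse cover of $I$ gives a partial action of a finite group on $A$, and extending this to a global action is another route to Theorem~\ref{main}(i). We have not seen that observation in print. Our proof of part (iii), and hence of Theorem~\ref{free}, depends on the supports, which an abstract cover does not provide.
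\end{remark}

\section{Steiner systems}\label{steinersection}

\subsection{Theorem~\ref{steiner}}
Theorem~\ref{free} produces a partial system, which has to be completed without losing its automorphisms.

\begin{prop}\label{complete}
Let $k\ge3$ and let $B$ be a finite partial $S(2,k)$. For every sufficiently large admissible $u$ there is an $S(2,k,u)$ $U\supseteq B$ such that the blocks of $U$ contained in $B$ are the blocks of $B$, and the action of $\Aut B$ on $B$ extends to an action on $U$ by automorphisms.
\end{prop}

For $k=3$ this is contained in \cite{Ca,DK}. Finite completions without regard to automorphisms go back to Ganter \cite{Ga}. For larger $k$ one cannot simply copy \eqref{mooreeq}, since the stabilizer of a block may induce $\Sym(k)$ on it. Instead we use the translates and dilates of the blocks in an affine space, in the manner of difference families \cite{Wi}. The remaining pairs are dealt with line by line, as in \cite{Ka}.

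We use the following notation.
\begin{itemize}
\item[(Q1)] $G:=\Aut B$ and $c:=k(k-1)|G|$. The numbers $\varepsilon$ and $h$ are those given by Theorem~\ref{keevash} for $\theta=1/c$.
\item[(Q2)] $q$ is a prime such that $q\equiv1\pmod{c(k-1)}$ and $q\ge(h+2)c^h/\varepsilon$. For $j\mid c$, $H_j$ is the subgroup of $\F_q^*$ of order $j$, and $H:=H_c$.
\item[(Q3)] The \emph{short blocks} are the $k$-subsets $\{0\}\cup aH_{k-1}$ and $aH_k$ of $\F_q$, for $a\in\F_q^*$. They are permuted by $H$, and two of them meet at most once. The graph $\Delta_0$ on $\F_q$ joins two points if they are in a short block, while $\Delta_1$ is the complete graph on $\F_q$.
\item[(Q4)] $m$ is a multiple of $ck(k-1)$, and $Z:=\mathbb Z/m\mathbb Z$. For $i=0,1$, the graph $\Lambda_i$ on $\F_q\times Z$ joins $(a,z)$ and $(a',z')$ if $a\ne a'$, except when $z=z'$ and $\{a,a'\}$ is an edge of $\Delta_i$. The group $H$ acts on $\Lambda_i$ by multiplication in the first coordinate.
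\end{itemize}
In either graph $\Delta_i$ the vertex 0 has degree $q-1$ and all degrees are divisible by $k-1$. Moreover, $\{a,-a\}$ is an edge whenever $a\ne0$, since $k-1$ or $k$ is even.

\begin{lemma}\label{lines}
If $m$ is sufficiently large then $\Lambda_0$ and $\Lambda_1$ have $H$-invariant $K_k$-decompositions.
\end{lemma}

\begin{proof}
Let $\Lambda:=\Lambda_i$ and $n:=qm$. The $m$ vertices $(0,z)$ are fixed by $H$, and all other vertex-orbits are regular. A nonidentity element fixing an edge would have to interchange two vertices $(a,z)$ and $(-a,z)$, but these are not adjacent. So all edge-orbits are regular. It therefore suffices to find a spanning subgraph $\Lambda'$ that contains exactly one edge from each orbit and satisfies the hypotheses of Theorem~\ref{keevash}: the images under $H$ of a decomposition of $\Lambda'$ then decompose $\Lambda$.

\smallskip
\emph{Common neighbors.} Choose one edge from each orbit, uniformly and independently. Consider distinct vertices $y_1,\dots,y_j$ with $j\le h$. All but at most $m+h(m+q+c)$ vertices $w$ are not fixed by $H$, are adjacent in $\Lambda$ to every $y_s$, and lie in the orbit of no $y_s$. For such a vertex $w$ the edges $\{w,y_s\}$ lie in different orbits, so all of them are chosen with probability $c^{-j}$.

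The number of common neighbors of $y_1,\dots,y_j$ in $\Lambda'$ depends on at most $hn$ of the choices, and each choice changes it by at most 2. By the bounded differences inequality, it differs from its mean by more than $n^{2/3}$ with probability at most $2\exp(-n^{1/3}/(2h))$. There are at most $hn^h$ sets to consider. Hence, for large $m$, we can fix $\Lambda'$ so that every such number differs from $c^{-j}n$ by at most
\begin{equation}\label{error}
m+h(m+q+c)+n^{2/3}.
\end{equation}

\emph{Divisibility.} The number of edges of $\Lambda$ is a multiple of $m$, so that of $\Lambda'$ is a multiple of $m/c$ and hence of $k(k-1)$. A fixed vertex has degree $(q-1)(m-1)/c$ in $\Lambda'$, which is divisible by $k-1$ by (Q2). Both statements hold for any choice of orbit representatives.

Let $O=aH\times\{z\}$ be a regular vertex-orbit. Since the images of $\Lambda'$ under $H$ partition the edges of $\Lambda$, the sum of the $\Lambda'$-degrees over $O$ is the $\Lambda$-degree of $(a,z)$. This is $(q-1)m-\deg_{\Delta_i}(a)$, a multiple of $k-1$.

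For $1\le s\le ck$, the edges from $(0,z+s)$ to $O$ form a single orbit. Thus $(0,z+s)$ has exactly one $\Lambda'$-neighbor in $O$, and we are free to change that neighbor. Remove these $ck$ edges and reattach them as follows. Give each of $c-1$ vertices of $O$ at most $k-2$ of them, so that its degree becomes divisible by $k-1$, and give the rest to the last vertex. By the preceding paragraph the degree of the last vertex is also divisible by $k-1$. No degree outside $O$ has changed, so we can do this for every $O$.

\smallskip
Each fixed vertex has been used for $k(q-1)$ orbits, and each other vertex is involved in at most $ck<kq$ changes. So each neighborhood has changed by at most $2kq$ vertices, and the error \eqref{error} has grown by at most $2hkq$. For large $m$ the total error is at most
\[
(h+2)m=(h+2)n/q\le\varepsilon c^{-h}n,
\]
and Theorem~\ref{keevash} applies.
\end{proof}

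\begin{proof}[Proof of Proposition~\ref{complete}]
Let $V$ be the $\F_q$-space with basis $B$, on which $G$ acts linearly. Call an affine line of $V$ \emph{special} if its direction is spanned by $x-y$ for two points $x,y$ of a block of $B$. Choose a set $P\ni1$ containing exactly one of $\lambda,-\lambda$ for each $\lambda\in\F_q^*$, and consider the $G$-invariant family of $k$-sets
\begin{equation}\label{dilates}
v+\lambda K\qquad(v\in V,\ \lambda\in P,\ K\text{ a block of }B).
\end{equation}
\emph{Distinct points $w,w'$ of $V$ lie in exactly one of these sets if their line is special, and in none otherwise.} For, an equation $w-w'=\lambda(x-y)$ with $x,y\in B$ and $\lambda\in P$ determines $x$, $y$ and $\lambda$, and then also $K$ and $v=w-\lambda x$.

Let $L$ run over representatives of the $G$-orbits of lines. The stabilizer $G_L$ has order prime to $q$, so it fixes a point of $L$, namely the centroid of any of its orbits on $L$. Identify $L$ affinely with $\F_q$, with that point as 0. Then $G_L$ acts on $L$ by multiplication by elements of $H$. Define a family $\mathcal B_L$ of $k$-subsets of $L\times Z$ using Lemma~\ref{lines}:
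\begin{itemize}
\item if $L$ is special, $\mathcal B_L$ is the decomposition of $\Lambda_1$;
\item otherwise $\mathcal B_L$ is the decomposition of $\Lambda_0$, together with the sets $D\times\{z\}$ for all short blocks $D$ and all $z\in Z$.
\end{itemize}
Let $G$ act on the first coordinate of $V\times Z$. Since $\mathcal B_L$ is $G_L$-invariant, $\mathcal B_{gL}:=g\mathcal B_L$ is well-defined for $g\in G$.

We next choose the parameters. Let $n_0$ be given by Theorem~\ref{keevash} for $\theta=1$, increased if necessary so that complete graphs on at least $n_0$ vertices satisfy condition (ii) there. Put $N:=ck(k-1)|V|$. Given a large admissible $u$, let $X$ be a set such that
\[
|X|\equiv u\pmod N,\qquad n_0\le|X|<n_0+N,
\]
and put $m:=(u-|X|)/|V|$. Then $m$ is as in (Q4), and tends to infinity with $u$ while $|X|$ stays bounded.

Since $|X|$ is admissible, $X$ carries a Steiner system. The graph on $X\cup Z$ whose edges are all pairs not contained in $X$ has degrees $m$ and $|X|+m-1$, and has $|X|m+\binom m2$ edges. For large $u$ it therefore has a $K_k$-decomposition $\mathcal Y$, by Theorem~\ref{keevash} with $\theta=1$.

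As in Section~\ref{moore}, let $U:=X\cup(V\times Z)$, so that $|U|=u$. Its blocks are
\begin{itemize}
\item[(M1)] the blocks of $X$,
\item[(M2)] for each $v\in V$, the copy of $\mathcal Y$ on $X\cup(\{v\}\times Z)$ obtained via $z\mapsto(v,z)$,
\item[(M3)] the sets $(v+\lambda K)\times\{z\}$, for $v+\lambda K$ as in \eqref{dilates} and $z\in Z$, and
\item[(M4)] the members of $\mathcal B_L$, for all lines $L$ of $V$.
\end{itemize}
A pair inside some $X\cup(\{v\}\times Z)$ is in exactly one block, of type (M1) or (M2). A pair $(v,z),(v',z')$ with $v\ne v'$ is also in exactly one block. That block has type (M3) if $z=z'$ and the line through $v$ and $v'$ is special, and type (M4) otherwise. Thus $U$ is an $S(2,k,u)$. The group $G$, acting trivially on $X$, preserves each type of block.

Identify $B$ with $B\times\{0\}$. Each block of $B$ is a block of type (M3). Conversely, a block of type (M3) containing two points of $B$ is the block of $B$ through them. A block of type (M1) or (M2) meets $B$ at most once. One of type (M4) meets $B$ at most twice, since no three basis vectors are collinear.
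\end{proof}

\begin{proof}[Proof of Theorem~\ref{steiner}]
By Theorem~\ref{free}, $A$ is a closed subset of a finite partial $S(2,k)$ $B$ whose automorphisms extend all isomorphisms between closed subsets of $A$. Apply Proposition~\ref{complete} to $B$. Since $\Aut B$ acts on $U$, the resulting extensions are even coherent.
\end{proof}

We do not know for which $t\ge3$ and $k$ the word ``partial'' can be omitted from Theorem~\ref{free}.

\subsection{Corollaries}\label{corollaries}
Finite groups have EPPA \cite{Ha}. The same is true without the associative law:

\begin{corollary}\label{quasi}
The class of finite quasigroups has coherent EPPA. So does the class of all finite algebras of any given finite signature without constants.
\end{corollary}

\begin{proof}
Partial algebras form a free amalgamation class. A partial algebra can be completed without losing automorphisms by letting each undefined value be the first argument. This proves the second assertion.

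A partial quasigroup is a set with a family of ordered triples $(x,y,z)$, read as $xy=z$, in which any two coordinates determine the third. View it as a structure with three partial binary functions. These structures form a free amalgamation class, so it suffices to complete a finite partial quasigroup $B$ in such a way that $\Aut B$ still acts. We use a switch like the one used for triple systems in \cite{Ca} and \cite[Sec.~4.1]{DK}.

Let $V$ have basis $B$ over $\F_4=\{0,1,\omega,\omega^2\}$, with the quasigroup operation $a\circ b:=\omega(a+b)$. For each triple $(x,y,z)$ of $B$, the rows $x,\ y+\omega^2z$ and the columns $y,\ x+\omega^2z$ form a $2\times2$ subsquare of the multiplication table, with entries $\omega(x+y)$ and $z$. A vector $y+\omega^2z$ is never in $B$, and it determines the ordered pair $(y,z)$, even if $y=z$. Hence each of the four cells determines the triple, and different triples give disjoint subsquares. Interchange the two entries in each of these subsquares. The result is a quasigroup that extends $B$ and is invariant under the linear action of $\Aut B$.
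\end{proof}

Let $\mathcal K$ be a free amalgamation class, the class of finite quasigroups, or the class of finite Steiner systems $S(2,k,u)$ for a fixed $k$ (degenerate members being allowed). Forming a free amalgam, and completing it as in Proposition~\ref{complete} or Corollary~\ref{quasi} if necessary, shows that $\mathcal K$ has the amalgamation property. So it has a Fra\"\i ss\'e limit $\mathbb M$: a countable union of a chain of members of $\mathcal K$, containing a copy of every member, in which each isomorphism between finite substructures extends to an automorphism. The limit of the Steiner triple systems is studied in \cite{BC}.

A topological group has \emph{ample generics} if, for every $n$, it has a comeager orbit on its $n$-tuples under simultaneous conjugation. The next deduction follows \cite{HHLS,KR,SS}.

\begin{corollary}
For each of these classes, $\Aut\mathbb M$ has ample generics and a dense locally finite subgroup. Each of its subgroups of index less than $2^{\aleph_0}$ is open.
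\end{corollary}

\begin{proof}
By \cite[Sec.~6]{KR}, ample generics imply the last assertion. Moreover, they exist provided that, for each $n$, the finite substructures equipped with $n$ partial automorphisms have the joint embedding property and a cofinal subclass with the amalgamation property. (To apply this with set-valued functions, replace the language by relations naming the orbits of $\Aut\mathbb M$ on tuples. The finite closed sets are cofinal, and the isomorphisms between them do not change.)

By EPPA, the members of $\mathcal K$ equipped with $n$ automorphisms form a cofinal subclass. Suppose that two of these contain a third, possibly empty. Corresponding automorphisms agree on the third, so they combine to give automorphisms of the free amalgam. These extend to its completion. This proves both required properties.

Choose finite substructures $A_1\subseteq A_1'\subseteq A_2\subseteq A_2'\subseteq\cdots$ with union $\mathbb M$, such that the partial automorphisms of $A_i'$ extend coherently to $A_{i+1}$. By coherence, extension embeds $\Aut A_i$ in $\Aut A_{i+1}$. The union of these finite groups acts on $\mathbb M$ and extends every isomorphism between finite substructures, so it is dense.
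\end{proof}

Finally, an inverse monoid is \emph{$F$-inverse} if each class of its least group congruence has a greatest element in the natural partial order. A \emph{cover} of an inverse monoid $J$ is an inverse monoid with a homomorphism onto $J$ that is injective on idempotents; see \cite{La}. The following result answered a question of Henckell and Rhodes \cite{HR}. Only the proof is new.

\begin{corollary}[Auinger, Bitterlich and Otto \cite{ABO}]\label{finverse}
Every finite inverse monoid $J$ has a finite $F$-inverse cover.
\end{corollary}

\begin{proof}
The Wagner--Preston representation realizes $J$ as a monoid of nonempty partial bijections of a finite set $A$, with identity element ${\rm id}_A$. Apply Proposition~\ref{key} to $I:=J\cup\{\emptyset\}$, and put
\[
\tilde J:=\{(p,\gamma)\in J\times\Gamma\mid\gamma\text{ extends }p\}.
\]
This is an inverse submonoid of $J\times\Gamma$. It projects onto $J$ by Proposition~\ref{key}(i), and the projection is injective on idempotents since these have second entry 1.

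By Proposition~\ref{key}(iv), each nonempty fiber of the projection to $\Gamma$ has a greatest element, given by the restriction of $\gamma$ to $A\cap\gamma^{-1}A$. Every group congruence identifies comparable elements, so these fibers are the classes of the least group congruence.
\end{proof}

\end{document}
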